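\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\T{\mathbb{T}} \def\D{\mathbb{D}} \def\HH{\mathbb{H}}
\def\ee{\mathbf{e}} \def\wO{\widetilde O}
\def\al{\alpha} \def\ta{\theta} \def\om{\omega} \def\vp{\varphi}
\def\de{\delta} \def\eps{\varepsilon}
\def\ol{\overline} \def\sm{\setminus}
\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\im}{Im} \DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist} \DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Accessibility of Cremer points and Siegel disks]
{Accessibility of Cremer points and Siegel disks of quadratic polynomials}
\author{Claude}
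\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic polynomial with an irrationally neutral fixed point.
We show, with no condition on the rotation number, that almost every external
ray from the corresponding rotation set lands: at the fixed point in the Cremer
case, and on the boundary of the Siegel disk otherwise. Hence every periodic
point of a connected quadratic Julia set is the landing point of a ray, and a
Cremer fixed point cuts the Julia set into continuum many components.
\end{abstract}

\maketitle

\section{Introduction}

The standard notions of polynomial dynamics are used as in \cite{Mi1}.

Suppose that a polynomial has connected Julia set. Then an external ray lands at
each of its repelling or parabolic periodic points \cite[\S18]{Mi1}. The
remaining periodic points of the Julia set are Cremer points, and this theorem
does not cover them. Let $f_\ta(z)=e^{2\pi i\ta}z+z^2$ have a Cremer point at
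$0$. The problem list \cite[\S1, Questions 4 and 6]{Bi} asks whether any rays
land at $0$, and whether the Julia set with $0$ removed has countably many
components. McMullen asked whether this Julia set contains biaccessible points.
Schleicher and Zakeri \cite{SZ} proved that the only candidates are $0$ and its
iterated preimages.

Most earlier results exhibit bad behavior. A ray may accumulate both at $0$ and
at its other preimage \cite{So}, the critical point is inaccessible \cite{Ki},
and the Julia set has no non-trivial locally connected monotone image \cite{BO}.
For general germs, a Cremer point may be inaccessible even from the complement of
its hedgehog \cite{Bis}. The postcritical set of $f_\ta$ is now well understood,
first for $\ta$ of high type \cite{Ch} and then in general \cite{DL,DLL,Li}.
However, a path to $0$ that avoids the postcritical set need not avoid the Julia
set. For Siegel disks, rays land on the boundary if the Julia set is locally
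connected, which holds for almost every $\ta$ \cite{Pe,PZ} but not for all
Brjuno numbers.

The purpose of this paper is to settle these questions for every rotation number.

\begin{dfn}\label{d:t}
Let $0<\al<1$ and $x\in\T=\R/\Z$. Put $b_j=1$ if $x+j\al\in[1-\al,1)$ modulo
$1$, and $b_j=0$ otherwise. We call $b_0,b_1,\dots$ the \emph{digits} of $x$ and
set $t_\al(x)=\sum_{j\ge0}b_j2^{-j-1}$.
\end{dfn}

For irrational $\al$, the angles $t_\al(x)$ parameterize the rotation set of the
doubling map with rotation number $\al$ \cite{BS}. Here is the main result.

\begin{thm}\label{t:main}
Let $\ta\in(0,1)$ be irrational. For Lebesgue almost every $x\in\T$, the external
ray of $f_\ta$ with argument $t_\ta(x)$ lands. It lands at $0$ if $0$ is a Cremer
point, and on the boundary of the Siegel disk otherwise.
\end{thm}

\begin{cor}\label{c:per}
Let $P$ be a quadratic polynomial with connected Julia set. Every periodic point
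of $J(P)$ is the landing point of an external ray. Continuum many rays land at
each Cremer periodic point, and on the boundary of each Siegel disk.
\end{cor}

\begin{cor}\label{c:cut}
If $0$ is a Cremer point of $f_\ta$, then $J(f_\ta)\sm\{0\}$ has continuum many
components. The biaccessible points of $J(f_\ta)$ are exactly $0$ and its
iterated preimages.
\end{cor}

The setting of Section \ref{s:back} is suggested by Blokh, Oversteegen and Timorin \cite{BOT}. They
uniformize the complement of an invariant continuum $K^*$ inside the filled Julia
set and pull back regions along $K^*$. The pullbacks shrink because the moments
spoiled by a critical point are rare. We take for $K^*$ the closed Siegel disk of
an approximating polynomial. Its critical point is recurrent and lies in $K^*$,
so the theorem of Ma\~n\'e used in \cite{BOT} gives no shrinking. We replace it
by the uniform bounds of Dudko and Lyubich \cite{DL} and an area estimate
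(Sections \ref{s:back} and \ref{s:tails}). This controls rays except near very
good rational approximations of $\ta$. There we show that rays follow a model
flow towards $0$ (Section \ref{s:long}).

Several other ideas are borrowed. Lemma \ref{l:delta} adapts the real bounds of
\'Swi\c{a}tek and Herman \cite{Sw} and a lemma of Yoccoz (see \cite{FM}). Lemma
\ref{l:A} is a version of the holomorphic motion argument of Buff and Ch\'eritat
\cite{BC}. The model flow is the usual one of parabolic implosion, and the nested
cones of Section \ref{s:main} are suggested by the model in \cite{Ch}. We do not
treat polynomials of higher degree.

\section{Preliminaries: rays and their arguments}

From now on $\ta$ is fixed. The letters $C$ and $c$ denote positive constants
that depend at most on $\ta$ and may change from line to line. We write
$\ee(w)=e^{2\pi iw}$, $\|x\|=\dist(x,\Z)$, and $\HH$ for the upper half-plane.

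\subsection{Rays}
For $\al\in\C$ let $f_\al(z)=\ee(\al)z+z^2$. Denote its critical point by
$\om_\al$, its filled Julia set by $K_\al$, and its Green function by $G_\al$.
If $2^{-s}>G_\al(\om_\al)$, let $z_\al(t,s)$ be the point with B\"ottcher
coordinate $\exp(2^{-s}+2\pi it)$. It depends holomorphically on $\al$, and
$f_\al(z_\al(t,s))=z_\al(2t,s-1)$. We call $s\ge0$ the \emph{time}.

For real $\al$, rays are hyperbolic geodesics of $\C\sm K_\al$, traversed with
constant speed. On $\{0<G_\al\le2\}$ the hyperbolic density is comparable to
$1/\dist(z,K_\al)$. If $\|t-t'\|\le2^{1-s}$, then $z_\al(t,s)$ and $z_\al(t',s)$
are a bounded hyperbolic distance apart. In that case
\begin{equation}\label{e:near}
|z_\al(t,s)-z_\al(t',s)|\le C\dist(z_\al(t,s),K_\al).
\end{equation}

\subsection{Arguments}
Clearly $2t_\al(x)=t_\al(x+\al)$ in $\T$. Let $\al$ be irrational, with
convergents $p_k/q_k$. Then $t_\al$ is strictly increasing on $[0,1)$, and its
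image spans an arc of length $1/2$. We ignore the countably many $x\in\Z\al$.
The points with given first $m$ digits form an arc, called an
\emph{$m$-cylinder}. The $m$-cylinders are the components of
$\T\sm\{0,-\al,\dots,-m\al\}$. Runs of equal digits have length at most
$1+1/\|\al\|$. So, for $\al$ near $\ta$,
\begin{equation}\label{e:sep}
\|t_\al(x)-t_\al(x')\|\ge c\,2^{-m}\quad
\text{if $x,x'$ lie in different $m$-cylinders.}
\end{equation}
Let $m_k(x)$ be the least $m\ge1$ such that the $m$-cylinder of $x$ has length
at most $2/q_k$. Then $m_k(x)\le q_k$ and $m_k(x)\le m_{k+1}(x)$.

Fix $n$ and write $p/q=p_n/q_n$, $q^+=q_{n+1}$. Let $A_j$ be the short open arc
between $-j\al$ and $-(j+q)\al$. The arcs $A_j$ with $0\le j<q^+$ are disjoint.
They have length $\|q\al\|\in(1/(2q^+),1/q^+)$ and total length at least
$1-q/q^+$. If $x\in A_j$ and $3q\le j\le q^+-3q$, we call $N_n(x)=j+q$ the
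\emph{exit time} of $x$.

\begin{lem}\label{l:exit}
We have $m_{n+1}(x)\le N_n(x)$. The first $N_n(x)-1$ digits of $t_\al(x)$ and
$t_{p/q}(x)$ agree.
\end{lem}

\begin{proof}
The $(j+q)$-cylinder of $x$ lies in $A_j$, which proves the first claim. The
digits $b_i$ and $b_{i+q}$ can differ only if $x\in A_i\cup A_{i+1}$. Hence the
first $j+q-1$ digits are $q$-periodic. The five adjacent arcs
$A_{j-2q},\dots,A_{j+2q}$ keep $x$ at distance at least $2\|q\al\|$ from
$0,-\al,\dots,-q\al$. These points move by at most $\|q\al\|$ when $\al$ moves to
$p/q$, so the first $q$ digits do not change.
\end{proof}

\subsection{Length and area}

\begin{lem}\label{l:area}
Let $\gamma$ be a geodesic segment of length at most $L$, where $L\ge1$, in a
hyperbolic plane domain. Suppose that the $\rho$-neighborhood of a lift of
$\gamma$ to the universal cover projects injectively onto a set $V$. Then the
Euclidean length of $\gamma$ is at most $C_\rho\sqrt{L\area V}$.
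\end{lem}

\begin{proof}
Cover $\gamma$ by $O(L)$ balls of radius $\rho/2$ whose doubles have bounded
overlap. Apply the mean value inequality to the derivative of the covering map on
each double, and then the Cauchy--Schwarz inequality.
\end{proof}

For $0<y\le\infty$ define the \emph{cone}
$\Gamma(x,y)=\{w\in\HH:|\re w-x|\le\im w\le y\}$.

\begin{lem}\label{l:cone}
Let $y\le1/10$, and let $\phi$ be univalent and bounded by $C$ on
$\{0<\im w<2y\}/\Z$. Then $\diam\phi(\Gamma(x,y))\le Cy^{1/4}$ for all $x$
outside a set of measure $Cy^{1/4}$.
\end{lem}

\begin{proof}
By the Koebe theorem the diameter is at most $C\int_0^y|\phi'(x+it)|\,dt$. The
integral of this over $x$ is at most $C\sqrt y$, because the image of $\phi$ has
bounded area. Apply Markov's inequality.
\end{proof}

\section{Preliminaries: Siegel disks and parabolic explosion}

\begin{thm}[\cite{Do,Pe,BS}; see also \cite{Za}]\label{t:bdd}
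Let $\al$ be of bounded type, and let $Z_\al$ be the Siegel disk of $f_\al$.
There is a homeomorphism $\vp_\al:\ol\D\to\ol{Z_\al}$, conformal in $\D$, with
$\vp_\al(1)=\om_\al$ and $f_\al(\vp_\al(\zeta))=\vp_\al(\ee(\al)\zeta)$. The Julia
set is locally connected, and the ray with argument $t_\al(x)$ lands at
$\vp_\al(\ee(x))$.
\end{thm}

An \emph{interval of level $k$} is the image under $\vp_\al\circ\ee$ of a segment
of length $\|q_k\al\|$.

\begin{thm}[{\cite[Theorem 1.1]{DL}}]\label{t:DL}
Let $\al$ be of bounded type. Let $I$ be an interval of some level, and let $3I$
be its union with the two adjacent intervals of that level. The family of curves
in $\widehat\C\sm Z_\al$ that join $I$ to $\partial Z_\al\sm3I$ has extremal width
bounded by an absolute constant.
\end{thm}

\begin{thm}[\cite{BC}]\label{t:BC}
Let $p/q$ be in lowest terms. There is a holomorphic function $\chi$ on the disk
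$|\de|^q<q^{-3}$, with $\chi(0)=0$, such that for $\de\ne0$ the points
$\chi(\ee(j/q)\de)$, $0\le j<q$, form a cycle of $f_{p/q+\de^q}$ of period $q$.
This cycle avoids $0$, and its multiplier is not $1$.
\end{thm}

We have $f_{p/q}^q(z)=z+A_0z^{q+1}+\dots$ with $A_0\ne0$. Hence
\[
f^q_{p/q+\eps}(z)/z=1+2\pi iq\eps+A_0z^q+O(|\eps|^2+|\eps z|+|z|^{q+1}).
\]
The multiplier $\mu$ of the above cycle is a function of $\eps=\de^q$.
Substituting $z=\chi(\de)$ gives
\begin{equation}\label{e:chi}
A_0\chi'(0)^q=-2\pi iq,\qquad \mu=1-2\pi iq^2\eps+O(\eps^2).
\end{equation}

\begin{lem}\label{l:par}
If $s\ge1$ and $|\al-p/q|<c/(q^4s)$, then $G_\al(\om_\al)<2^{-s}$. For $\al,\al'$
in the concentric disk of half the radius, and for $s'\le s$,
\[
|z_\al(t,s')-z_{\al'}(t,s')|\le Cq^4s\,|\al-\al'|.
\]
\end{lem}

\begin{proof}
On $|\eps|<q^{-3}$ the function $(\mu-1)/(-2\pi iq^2\eps)$ has no zeros, equals
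$1$ at $0$, and is bounded by $C^q$. By the Borel--Carath\'eodory inequality for
its logarithm, it equals $1+O(q^4|\eps|)$ for $|\eps|\le cq^{-4}$. Thus
$|\mu|^2=1+4\pi q^2\im\eps+O(q^6|\eps|^2)$. Put $u=1/\eps$. If $C_1$ is large and
$\im u>C_1q^4$, the cycle is attracting. If $\im u\le0$, then $0$ is
non-repelling. So, on $|u|>C_1q^4$, the bounded subharmonic function
$G_\al(\om_\al)$ of $u$ vanishes outside the strip $0<\im u\le C_1q^4$. By the
Phragm\'en--Lindel\"of principle it is at most $C\exp(-c|u|/q^4)$. This proves the
first claim. The second is Cauchy's estimate.
\end{proof}

\section{Backward stability}\label{s:back}

Fix $k_0$ so large that $q_{k_0}\|\ta\|>100$; it will be increased once. Call
$\al$ \emph{admissible} if it is of bounded type and has the same first $k_0+1$
partial quotients as $\ta$. In this section and the next, $\al$ is admissible,
$q_k$ are its denominators, $k\ge k_0$, and we often omit the subscript $\al$.
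The constants in Lemmas \ref{l:basic}--\ref{l:delta} are absolute.

Put $\Omega=\C\sm\ol Z$ and $v=f(\om)$. Let $\varpi:\HH\to\Omega$ be a universal
covering with deck group $\Z$. It identifies $\partial Z$ with $\R/\Z$, and
$f|_{\partial Z}$ with a circle homeomorphism $h$. Lengths $|I|$ of arcs refer to
this coordinate. Let $\de_k\le1/2$ be the least length of an interval of level
$k$.

The disk $\ol{Z'}$ symmetric to $\ol Z$ about $\om$ meets $\ol Z$ only at $\om$,
and $f^{-1}(\Omega)=\Omega\sm\ol{Z'}$. The lifts of $f^{-1}$ are univalent maps
$B:\HH\to\HH$ with $B(w+2)=B(w)+1$. We call them \emph{branches}. Let $I\subset\R$
be an open interval that contains no lift of $v$. Each lift of $h^{-1}$ to $I$ is
the boundary value of a branch, and this branch extends by reflection to a
univalent map of $\C\sm(\R\sm I)$. An \emph{$m$-fold branch at $u\in\R$} is a
composition $H$ of $m$ branches that extend in this way along the backward orbit
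of $u$. Set
\[
D(H,u)=\dist_{\HH}\bigl(H(u+i),H(u)+i\bigr).
\]
By the Schwarz lemma, $D$ is subadditive under composition.

\begin{lem}\label{l:basic}
We have $|h^{-1}(I)|\ge|I|/2$ for every arc $I$, and $D(B,u)\le C$ for every
$1$-fold branch. The lengths of adjacent intervals of level $k$ have ratio at most
an absolute constant $\Lambda$.
\end{lem}

\begin{proof}
Comparing the Green functions of $\Omega$ and $f^{-1}(\Omega)$ gives
$\im B(w)\ge\frac12\im w$, and the first claim follows. The branch $B$ maps the
unit interval around $u$ between lifts of $v$ onto a unit interval. The Koebe
theorem at its midpoint gives $|B(u+i)-B(u)|\le C$, and so $D(B,u)\le C$.

Let $I^\pm$ be the neighbors of an interval $I$ of level $k$. The arc $3I$ is
disjoint from $h^{-1}(3I)$, so $|3I|\le2/3$. Theorem \ref{t:DL} bounds the
cross-ratio of the four endpoints, that is, $|I||3I|\le C|I^-||I^+|$. Hence
$|I|\le C|I^\pm|$.
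\end{proof}

In particular, overlapping intervals of the same level have comparable lengths.

\begin{lem}\label{l:D}
Let $m\le q_{k+1}$. Then $D(H,u)\le C\log(1/\de_k)$ for every $m$-fold branch, and
$|h^{-m}(I)|\ge\de_k^C|I|$ for every arc $I$.
\end{lem}

\begin{proof}
Let $u_j$ be the backward orbit of $u$. Let $T_j$ be the union of four
consecutive intervals of level $k$ with middle endpoint $u_j$. The interior of
$T_j$ contains $v$ for at most four $j<m$, because $\|l\al\|\ge\|q_k\al\|$ for
$0<l<q_{k+1}$. By Lemma \ref{l:basic} these steps contribute $O(1)$ to $D$.

The other steps form at most five blocks. The composition $H_1$ over a block is
univalent on the plane slit along $\R\sm T_j$ and maps $T_j$ onto some $T_l$. The
middle two intervals of $T_j$ lie at distance at least $\de_k$ from its ends, and
their image has length between $\de_k$ and $1$. By the Koebe theorem,
$\de_k^C\le H_1'(u_j)\le\de_k^{-C}$, and $H_1(u_j+i\de_k/10)$ is a bounded
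hyperbolic distance from $u_l+i\de_kH_1'(u_j)/10$. Hence
$D(H_1,u_j)\le C\log(1/\de_k)$.

Finally, Julia's lemma gives $H'(u)\ge\im H(u+i)\ge e^{-D(H,u)}$.
\end{proof}

\begin{lem}\label{l:delta}
Let $k>k_0$ and $q_{k+1}=aq_k+q_{k-1}$. Then $\de_k\ge\de_{k-1}e^{-Ca}$ and
$\de_k\ge\de_{k-1}^C/a^2$.
\end{lem}

\begin{proof}
Any $a+1$ consecutive intervals of level $k$ cover an interval of level $k-1$.
With Lemma \ref{l:basic} this gives the first inequality. For the second, write
$q=q_k$ and $\de=\de_{k-1}$.

\smallskip\noindent\textbf{Step 1.} \emph{The two intervals of level $k$ with
endpoint $\om$ have length at least $c\de$.}

Place $\om$ at $0\in\R$, and let $\eta$ be the larger of the two lengths. Let $Y$
be the lift of $\ol{Z'}$ attached at $0$. By symmetry, $\partial Z'$ carries half
of the harmonic measure of $f^{-1}(\Omega)$ at infinity. So $Y$ is not contained
in a small half-disk about $0$. Put $\rho=c_0\de$, where $c_0$ is a small absolute
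constant. We may assume that $R=\rho/\eta>1$, and we must show that $R\le C$.

Every semicircle about $0$ with radius in $(\eta,\rho)$ meets $Y$. Follow it from
each of its ends until it first meets a lift of $\ol{Z'}$. We get two families of
arcs whose angular lengths at each radius add up to at most $\pi$. So one family,
say the one starting on $[\eta,\rho]$, has extremal width at least
$\frac2\pi\log R$. The inverse of a branch maps it conformally to a family of
curves in $\HH$ joining $h([\eta,\rho])$ to the complement in $\R$ of the unit
interval $h((0,1))$. Since $|h([0,\rho])|\le2\rho$, the width of the image family
is at most $\frac1\pi\log(|h([0,\rho])|/|h([0,\eta])|)+C$. Thus
\[
|h([0,\rho])|\ge cR^2\,|h([0,\eta])|.
\]
The interval of level $k$ with right endpoint $\rho$ lies in $[-\eta,\rho]$. Hence
$h^q([0,\rho])\subset[-3\Lambda\rho,3\Lambda\rho]\subset(-\de/2,\de/2)$. The
interval $(-\de,\de)$ contains no point $h^j(\om)$ with $0<j<q$. By the Koebe
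theorem, $h^{-(q-1)}$ has bounded distortion on $(-\de/2,\de/2)$. Therefore
$|h^q([0,\rho])|\ge cR^2|h^q([0,\eta])|$. The left side is at most
$6\Lambda\rho$, and $|h^q([0,\eta])|\ge\eta/\Lambda^2$. So $R^2\le CR$.

\smallskip\noindent\textbf{Step 2.} \emph{Let $I\ni\om$ be the arc between
$h^q(\om)$ and $h^{q_{k-1}}(\om)$. Intervals of level $k$ with an endpoint in
$\ol I$ have length at least $\de^C/a^2$.}

By Step 1 and Lemma \ref{l:D}, the intervals of level $k$ at $\om$ and at
$h^{q_{k-1}-q}(\om)$ have length at least $\de^C$. The map $h^q$ sends these two
points to the ends of $I$. By Lemma \ref{l:basic}, the same bound holds for
intervals of level $k$ within four such intervals of either end.

The interior of $I$ contains no point $h^j(\om)$ with $1\le j\le q$. So $h^{-q}$
extends univalently to the plane slit along $\R\sm I$. Let $d(u)>0$ be the length
of the interval between $u$ and $h^{-q}(u)$. Consider the points of $I$ separated
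from its ends by at least two intervals of level $k$. For some $M=\de^{-C}$, the
Koebe theorem gives $|d''|\le M$ on the $M^{-1/2}$-neighborhood of these points.
Since $0<d\le1$, Taylor's formula gives $|d'|\le2\sqrt{Md}$ at these points. So
$\sqrt d$ is $\sqrt M$-Lipschitz there. Along an orbit $u_{j+1}=h^{-q}(u_j)$ we
have $|u_{j+1}-u_j|=d(u_j)$, and $d(u_{j+1})$ is comparable to $d(u_j)$. Hence
\[
|d(u_{j+1})^{-1/2}-d(u_j)^{-1/2}|\le C\sqrt M.
\]
The orbit comes within three intervals of an end of $I$ in at most $a+2$ steps.
This proves Step 2.

\smallskip
Every point visits $\ol I$ within $q$ iterates. So Step 2 and Lemma \ref{l:D} give
the bound for all intervals of level $k$.
\end{proof}

\begin{prop}\label{p:hyp}
For $k>k_0$, a lift to $\HH$ of the part $0\le s\le q_{k+1}$ of the ray with
argument $t(x)$ has hyperbolic diameter at most $C(\sqrt{q_k}+\log q_{k+1})$.
\end{prop}

\begin{proof}
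Put $\lambda_k=\log(1/\de_k)$ and
$\Sigma_k=\sum_{j\le k}\sqrt{q_j}\le C\sqrt{q_k}$. We claim that
$\lambda_k\le C_1\Sigma_{k+1}$ for a suitable $C_1$. For $k=k_0$ this follows from
Lemma \ref{l:basic}, since a fixed number of consecutive intervals cover the
circle. Suppose that it holds for $k-1$, and use Lemma \ref{l:delta}. If
$a\le\sqrt{q_k}$, then $\lambda_k\le\lambda_{k-1}+C\sqrt{q_k}\le C_1\Sigma_{k+1}$.
Otherwise $q_{k+1}\ge q_k^{3/2}$, and
$\lambda_k\le CC_1\sqrt{q_k}+2\log q_{k+1}\le C_1\sqrt{q_{k+1}}$, provided that
$k_0$ is large enough. This proves the claim. One more use of Lemma \ref{l:delta}
gives
\begin{equation}\label{e:lam}
\lambda_k\le C(\sqrt{q_k}+\log q_{k+1}).
\end{equation}

Let $\zeta(x,s)$ be a lift of the ray, and let $u(x)\in\R$ be its landing point.
Segments of unit time have bounded hyperbolic length, and
$c\le\im\zeta(x,0)\le C$. The number $M=\sup_x|\zeta(x,0)-u(x)|$ is finite by
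local connectivity. We have $\zeta(x,1)=B(\zeta(x+\al,0))$, where $B$ is the branch
with $B(u(x+\al))=u(x)$. Lemma \ref{l:basic} and the relation $B(w+2)=B(w)+1$ give
$M\le M/2+C$. So $\zeta(x,0)$ is a bounded hyperbolic distance from $u(x)+i$,
uniformly in $x$ and $\al$.

Now let $m=\lfloor s\rfloor$. Then $\zeta(x,s)=H(\zeta(x+m\al,s-m))$ for an
$m$-fold branch $H$ at $u(x+m\al)$. Thus the distance from $\zeta(x,s)$ to
$u(x)+i$ is at most $D(H,u(x+m\al))+C$. Apply Lemma \ref{l:D} and \eqref{e:lam}.
\end{proof}

\section{Tails of rays}\label{s:tails}

\begin{dfn}
A level $k$ of an irrational number is \emph{long} if $\log q_{k+1}>q_k^{0.9}$.
\end{dfn}

Set $\kappa=1/40$.

\begin{prop}\label{p:tail}
Let $\al$ be admissible, with no long levels $k\ge n$, where $n>k_0$. For all $x$
outside a set of measure $Cq_n^{-\kappa}$, the part $s\ge m_n(x)$ of the ray with
argument $t(x)$ has diameter at most $Cq_n^{-\kappa}$.
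\end{prop}

\begin{proof}
Fix $k\ge n$. The bound of Proposition \ref{p:hyp} is at most $L=Cq_k^{0.9}$. Let
$\ell=\lceil C_2L\rceil$, with $C_2$ large. The $m_k(x)$-cylinders of the points
$x$ partition $\T$ into arcs $W$ of length at most $2/q_k$. For $x\in W$ put
$m(x)=m_k(x)+\ell$. We split the ray at this time.

Let $\Omega_m=f^{-m}(\Omega)$. The covering $f^m$ identifies $\Omega_m$ with
$\HH/2^m\Z$. In this coordinate $z(t,m)$ has imaginary part comparable to $1$, and
real part $-2^mt+\mathrm{const}+O(1)$. Let $V_x$ be the hyperbolic ball of radius
$L+1$ about $z(t(x),m)$ in $\Omega_m$, where $m=m(x)$. Since $m\ge C_2L$, this ball
is embedded and lies in the bounded set $\{G\le2\pi\}$. By Proposition
\ref{p:hyp}, the part $m\le s\le m+q_{k+1}$ of the ray is within distance $L$ of
its center. By Lemma \ref{l:area}, this part has Euclidean diameter at most
$C\sqrt{L\area V_x}$.

We claim that $V_x\cap V_{x'}=\varnothing$ if $x,x'$ lie in different arcs $W$.
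Let $m=m(x)\le m'=m(x')$. Then $\Omega_{m'}\subset\Omega_m$ and $m'\le m+q_k$. If
the balls meet, then $z(t(x),m)$ and $z(t(x'),m)$ are within distance $3L+2$ in
$\Omega_m$. Hence $\|t(x)-t(x')\|\le Ce^{3L}2^{-\ell}2^{-m_k(x)}$. For large $C_2$
this contradicts \eqref{e:sep}.

The part $m_k(x)\le s\le m(x)$ of the ray is a geodesic of $\C\sm K$ of length
$O(L)$. Let $V'_x$ be its hyperbolic neighborhood of a small fixed radius. By
\eqref{e:sep}, $V_x'\cap V_{x'}'=\varnothing$ if $x,x'$ lie in different arcs $W$.
By Lemma \ref{l:area}, this part has diameter at most $C\sqrt{L\area V'_x}$.

Let $d_k(x)$ be the diameter of the part $m_k(x)\le s\le q_{k+1}$. Summing the
areas over the arcs $W$, we obtain
\[
\int_\T d_k(x)^2\,dx\le CL/q_k\le Cq_k^{-0.1}.
\]
So $d_k\le q_k^{-\kappa}$ outside a set of measure $Cq_k^{-\kappa}$. The parts for
consecutive $k$ overlap, and $q_{k+2}\ge2q_k$. It remains to sum over $k\ge n$.
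\end{proof}

\section{Long levels}\label{s:long}

Now $p_k/q_k$ are the convergents of $\ta$, and $n$ is a sufficiently large long
level of $\ta$. Write
\[
p/q=p_n/q_n,\quad q^+=q_{n+1},\quad Q=\exp\sqrt q,\quad y=q^{-1/2},\quad
S_n=\exp(q^{3/4}).
\]
Note that $e^{2\pi qy}=Q^{2\pi}$. The symbol $\wO(b)$ denotes a quantity of modulus
at most $q^Cb$.

For $\sigma\in\{0.7,0.8\}$ choose an admissible number $\ta[n,\sigma]$ as follows.
It has the same convergents as $\ta$ up to $p/q$. Its next denominator lies between
$\exp(q^\sigma)$ and $2\exp(q^\sigma)$, and all further partial quotients equal $1$.
This number has no long levels $k\ge n$, and
$|\ta-\ta[n,\sigma]|\le\exp(-q^\sigma)$.

\subsection{A coordinate in which $f_\ta$ is almost a rotation}
Let $U_s=\{G_\ta<2^{-s}\}$. Let $\phi_s:\D\to U_s$ be the conformal map with
$\phi_s(0)=0$ and $r_s=\phi_s'(0)>0$. Since $|f_\ta(z)|\le|z|+|z|^2$, a point with
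$|z|\le1/(s+5)$ stays in the closed unit disk for $s+4$ iterates. Hence
$r_s\ge1/(s+5)$. So we can choose an integer $s_n\in[Q,2Q]$ with
$\log(r_{s_n-1}/r_{s_n})=\wO(1/Q)$. Put $r=r_{s_n}\ge c/Q$ and
$\Phi(w)=\phi_{s_n}(\ee(w))$.

\begin{lem}\label{l:rot}
For complex $\al$ with $|\al-\ta|\le1/Q$, there is a holomorphic map $F_\al$ on
$\{\im w>1/(4q)\}$ with $\Phi\circ F_\al=f_\al\circ\Phi$ and
$F_\al(w)=w+\ta+\wO(1/Q)$.
\end{lem}

\begin{proof}
Let $s=s_n$. The maps $\phi_{s-1}^{-1}\circ f_\ta\circ\phi_s$ and
$\phi_{s-1}^{-1}\circ\phi_s$ are self-maps of $\D$ fixing $0$. Their derivatives
at $0$ are $\ee(\ta)r_s/r_{s-1}$ and $r_s/r_{s-1}$. Divide each by $\zeta$ and
apply the Schwarz--Pick lemma. On $|\zeta|\le1-c/q$ the maps equal
$\ee(\ta)\zeta(1+\wO(1/Q))$ and $\zeta(1+\wO(1/Q))$. This proves the case
$\al=\ta$. In general $f_\al(z)-f_\ta(z)=O(|z|/Q)$, and $|\Phi/\Phi'|\le Cq$ on
$\{\im w>1/(8q)\}$ by the Koebe theorem.
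\end{proof}

On $\{\im w>1/(2q)\}$ put $\xi_\al(w)=F_\al^q(w)-w-p$. There we have
$\xi_\al=\wO(1/Q)$ and $F_\al'=1+\wO(1/Q)$.

\begin{lem}\label{l:speed}
Let $\im w\ge y$. A path in $\C\sm K_\ta$ of hyperbolic length $\wO(1)$ that starts
at $\Phi(w)$ lifts by $\Phi$ to a path of length $\wO(1/Q)$.
\end{lem}

\begin{proof}
Let $\im w\ge1/q$ and $z=\Phi(w)\notin K_\ta$. The disk of radius $4|\xi_\ta(w)|$
about $w$ meets $\Phi^{-1}(K_\ta)$. Otherwise Harnack's inequality would give
$G_\ta(f_\ta^q(z))<2G_\ta(z)$. Thus $\dist(z,K_\ta)=\wO(|\Phi'(w)|/Q)$, and the
claim follows from the estimate for the hyperbolic density.
\end{proof}

\begin{lem}\label{l:avg}
Let $u$ be holomorphic, $1$-periodic and bounded by $M$ on $\{\im w>1/q\}$.
Suppose that $|u(w+p/q)-u(w)|\le\eta$ for $\im w\ge y$. Then
$|u(w)-u(i\infty)|\le q\eta+CMQ^{-2\pi}$ for $\im w\ge y$.
\end{lem}

\begin{proof}
The average of $u(w+jp/q)$ over $0\le j<q$ is within $q\eta$ of $u(w)$. It is a
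function of $\ee(qw)$, and the Schwarz lemma applies to it.
\end{proof}

\subsection{The normal form}
With $A_0$ as in \eqref{e:chi}, put $A=A_0r^q/(2\pi i)$. Then
$\xi_{p/q}(w)\sim A\ee(qw)$ as $\im w\to\infty$. The maximum principle gives
$A=\wO(1/Q)$.

\begin{lem}\label{l:A}
We have $|A|\ge q^{-C}/Q$.
\end{lem}

\begin{proof}
Let $s=s_n$, and let $R=c/(q^4s)$ be the radius from Lemma \ref{l:par}. For
$|\al-p/q|<R$ the analytic Jordan curve $t\mapsto z_\al(t)=z_\al(t,s)$ surrounds
$K_\al$ and moves holomorphically. Let $\nu$ be the harmonic measure of $U_s$ at
$0$, viewed as a smooth measure on the angles $t$. Define
\[
P_\al(z)=\int\log|z-z_\al(t)|\,d\nu(t)-\log|z|.
\]
Then $P_\ta=0$ on $\partial U_s$, and $\int\log|z_\ta(t)|\,d\nu=\log r$.

Fix $t'$. For large $C$, the functions $\log(C/|z_\al(t')|)$ and
$\int\log(C/|z_\al(t')-z_\al(t)|)\,d\nu(t)$ are positive and harmonic in $\al$. At
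$\al=\ta$ they are equal and less than $q$. Put $R'=R/q^3$; then $|\ta-p/q|<R'$.
By Harnack's inequality both functions vary by $O(q^{-2})$ on $|\al-p/q|\le R'$.
For such $\al$ we get $P_\al\ge-Cq^{-2}$ on the curve, and hence inside it. We also
get $\int\log|z_{p/q}(t)|\,d\nu=\log r+O(q^{-2})$.

The function $P_{p/q+\de^q}(\chi(\de))+\log|\de|$ is harmonic on $|\de|^q\le R'$.
Comparing its value at $0$ with its boundary values yields
\[
\log r-\log|\chi'(0)|\ge\tfrac1q\log R'-Cq^{-2}.
\]
By \eqref{e:chi}, $|A|=qr^q/|\chi'(0)|^q\ge cR'$.
\end{proof}

\begin{lem}\label{l:nf}
If $|\al-\ta|\le1/(2Q)$ and $\im w\ge y$, then
\[
\xi_\al(w)=(q\al-p)\bigl(1+\wO(1/Q)\bigr)+A\ee(qw)\bigl(1+\wO(1/Q)\bigr).
\]
\end{lem}

\begin{proof}
First let $\al=p/q$, and write $F=F_\al$, $\xi=\xi_\al$. The function
$u=\xi/\ee(qw)$ is $\wO(1/Q)$ by the maximum principle, and $u(i\infty)=A$. Since
$F$ commutes with $F^q$,
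\[
\xi(F(w))=F(w+\xi(w))-F(w)=\xi(w)(1+\wO(1/Q)).
\]
Also $F(w)=w+p/q+\wO(1/Q)$. Therefore $u(w+p/q)=u(w)+\wO(Q^{-2})$. Lemmas
\ref{l:avg} and \ref{l:A} give $u=A+\wO(Q^{-2})=A(1+\wO(1/Q))$.

Next, $g=\partial F_\al/\partial\al$ is $\wO(1)$ by Cauchy's estimate, and
$g(i\infty)=1$. By the chain rule and the Schwarz lemma, for $\im w\ge y$,
\[
\frac{\partial\xi_\al}{\partial\al}(w)=\sum_{j<q}g(w+jp/q)+\wO(1/Q)=q+\wO(1/Q).
\]
Integrate from $p/q$ to $\al$.
\end{proof}

\subsection{Periodic rays}
We first show that a periodic ray reaches the region where the normal form holds.

\begin{lem}\label{l:entry}
There are $x_0\in\T$ and $m\le2\exp(q^{0.7})$ such that
$z_\ta(t_{p/q}(x_0),m)=\Phi(w)$ with $\im w>3y$.
\end{lem}

\begin{proof}
Let $\al=\ta[n,0.7]$, and let $q'$ be its denominator following $q$. Put
$X=\vp_\al(\{|\zeta|\le\exp(-2\pi/\sqrt{q'})\})$. On $Z_\al$ the map $f_\al^q$ is
conjugate to a rotation by less than $1/q'$ of a turn. By Cauchy's estimate,
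$|f_\al^q(z)-z|\le C/\sqrt{q'}$ on $X$. On the Jordan curve $\Phi(\{\im w=4y\})$,
Lemmas \ref{l:A} and \ref{l:nf} and the Koebe theorem give
$|f_\al^q(z)-z|\ge Q^{-C}$. This is much larger than $1/\sqrt{q'}$. Since $X$ is
connected and contains $0$, it lies inside the curve.

Apply Proposition \ref{p:tail} to $\al$ at level $n+1$, and Lemma \ref{l:cone} to
$\vp_\al\circ\ee$ with height $1/\sqrt{q'}$. The exceptional sets have measure
$O((q')^{-\kappa})$. The points whose exit time for $\al$ is at most
$q'\exp(-q^{0.6})$ have much larger measure, namely at least $c\exp(-q^{0.6})$.
Choose a non-exceptional point $x_0$ among them, and let $m$ be its exit time.

By Lemma \ref{l:exit} and Theorem \ref{t:bdd}, the point $z_\al(t_\al(x_0),m)$ is
within $C(q')^{-\kappa}$ of $\vp_\al(\ee(x_0))$, and hence of $X$. By Lemma
\ref{l:exit} and \eqref{e:near}, so is $z_\al(t_{p/q}(x_0),m)$. By Lemma
\ref{l:par}, replacing $\al$ with $\ta$ moves the last point by
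$\wO(\exp(-q^{0.6}))$. Both errors are much smaller than $Q^{-C}$, whereas the
curves $\Phi(\{\im w=4y\})$ and $\Phi(\{\im w=3y\})$ are at least $Q^{-C}$ apart.
\end{proof}

\begin{prop}\label{p:flow}
There is $\gamma_n\in\R$ such that $\Phi_n(w)=\Phi(w+\gamma_n)$ has the following
property. For all $x$ outside a set of measure $O(1/q)$, the exit time $N_n(x)$ is
defined and is at least $q^+/q$, and
\[
z_\ta(t_\ta(x),s)=\Phi_n\Bigl(x+i\frac{\log s}{2\pi q}+O(y)\Bigr)
\quad\text{for } S_n\le s\le N_n(x).
\]
\end{prop}

\begin{proof}
Take $x_0$ and $m$ from Lemma \ref{l:entry}. Let $w(s)$ be the continuous lift by
$\Phi$ of the ray with argument $t_{p/q}(x_0)$, near time $m$. By Lemma
\ref{l:speed}, $w(s)$ moves by $\wO(1/Q)$ in time $q$ as long as $\im w\ge y$. The
ray is invariant under $f_\ta^q$. So in this region
$w(s)=w(s+q)+\xi_\ta(w(s+q))$.

The ray is outside $U_{s_n}$ at time $s_n$. Hence there is a least $k_1\ge1$ such
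that $s_*=m-k_1q$ satisfies $\im w(s_*)\le2y$. Put
\[
V_k=\frac{\ee(-q\,w(s_*+kq))}{2\pi iqA},\qquad b=2\pi q(q\ta-p).
\]
Then $1\le|V_0|\le Q^C$, $|V_{k_1}|\ge Q^6|V_0|$, and $|b|<2\pi q/q^+$. As long as
$\im w\ge y$, Lemma \ref{l:nf} gives
\[
V_{k+1}=(1+ib)V_k+1+(1+|bV_k|)\,\wO(1/Q).
\]
Let $kq\le(1-1/q)q^+$, so that $|b|k\le2\pi(1-1/q)$. In this range $|1+ib|^k\le C$
and $|bV_k|\le C$. Since also $|bV_0|\le1/Q$, summation gives
\[
V_k=V_0+E_k+\wO(k/Q),\qquad
E_k=\frac{e^{ibk}-1}{ib}=e^{ibk/2}\,\frac{\sin(bk/2)}{b/2}.
\]
Here $ck/q\le|E_k|\le k$ and $|\arg E_k|<\pi$. Taking $k=k_1$, we see that
$k_1\ge Q^5|V_0|$. Therefore $V_k=E_k(1+\wO(1/Q))$ for $k\ge k_1$. In particular
$|V_k|>Q|V_0|$, so that $\im w>2y$. By induction, these estimates hold for all
$k\ge k_1$ in the stated range.

Now take logarithms. We have $\log|A|=O(\sqrt q)$, and $s_*$ is much smaller than
$S_n$. So, for some $\gamma_n\in\R$ and all $S_n\le s\le(1-1/q)q^+$,
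\[
w(s)=x_0+\gamma_n+i\frac{\log s}{2\pi q}+O(y).
\]
For $0\le j<q$, the map $f_\ta^j$ sends our ray to the ray with argument
$t_{p/q}(x_0+jp/q)$. It decreases the time by $j$ and adds $jp/q+\wO(1/Q)$ to $w$.
The function $t_{p/q}$ is constant on each arc $[l/q,(l+1)/q)$. Thus the formula in
the statement holds with $t_{p/q}(x)$ in place of $t_\ta(x)$, for all $x$ and all
$S_n\le s\le(1-2/q)q^+$.

Outside a set of measure $O(1/q)$ we have $q^+/q\le N_n(x)\le(1-2/q)q^+$. For
$s\le N_n(x)$, the points $z_\ta(t_\ta(x),s)$ and $z_\ta(t_{p/q}(x),s)$ are a
bounded hyperbolic distance apart by Lemma \ref{l:exit}. Apply Lemma
\ref{l:speed}.
\end{proof}

\section{Main theorem}\label{s:main}

Let $n<n'$ be consecutive, sufficiently large long levels of $\ta$. The symbols
$q$, $q^+$, $Q$, $y$ and $\wO$ refer to $n$. Write $z(x,s)=z_\ta(t_\ta(x),s)$.

\begin{lem}\label{l:link}
For all $x$ outside a set of measure $O(1/q)$, the part $N_n(x)\le s\le S_{n'}$ of
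the ray $z(x,s)$ has diameter at most $C(q^+)^{-\kappa}$.
\end{lem}

\begin{proof}
Let $\al=\ta[n',0.8]$, $\eps=\exp(-q_{n'}^{0.8})$ and $S=S_{n'}$. Discard the points
$x$ for which $N_n(x)$ is undefined. Also discard those with
$\|x+j\ta\|\le2S\eps$ for some $0\le j\le S+1$; they have measure $O(S^2\eps)$. Each
remaining $x$ has the same first $\lceil S\rceil$ digits and the same exit time
$N_n(x)$ for $\al$ as for $\ta$.

The number $\al$ has no long levels $k\ge n+1$. By Proposition \ref{p:tail} and
Lemma \ref{l:exit}, outside a further set of measure $C(q^+)^{-\kappa}$, the points
$z_\al(t_\al(x),s)$ with $s\ge N_n(x)$ are within $C(q^+)^{-\kappa}$ of their
landing point. For $s\le S$, the same holds for $z_\al(t_\ta(x),s)$ by
\eqref{e:near}. By Lemma \ref{l:par} at $p_{n'}/q_{n'}$, replacing $\al$ with $\ta$
moves these points by at most $Cq_{n'}^4S\eps\le(q^+)^{-\kappa}$.
\end{proof}

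Put
\[
d_n=\frac{\log q^+}{2\pi q}>\frac{q^{-0.1}}{2\pi},\qquad
\Delta_n=\frac1{2\pi}\log\frac{r_{s_n}}{r_{s_{n'}}}.
\]

\begin{lem}\label{l:shift}
We have $\Delta_n=d_n+O(q^{-1/8})$. If $\im w\ge y$, then
$\Phi_{n'}(w)=\Phi_n(w+i\Delta_n+O(q^{-1/8}))$.
\end{lem}

\begin{proof}
Lift the inclusion $U_{s_{n'}}\subset U_{s_n}$ to a univalent map
$\iota:\HH\to\HH$ with $\Phi_n\circ\iota=\Phi_{n'}$. Then $\im\iota(w)\ge\im w$. The
function $u(w)=\iota(w)-w$ is $1$-periodic, and $u(i\infty)=\gamma+i\Delta_n$ with
$\gamma$ real. By the Koebe theorem, $u-u(i\infty)=\wO(1)$ for $\im w>1/q$. The map
$\iota$ conjugates the lifts of $f_\ta$ given by Lemma \ref{l:rot} at levels $n'$
and $n$. Hence $u(w+p/q)=u(w)+\wO(1/Q)$ for $\im w\ge y$. By Lemma \ref{l:avg},
\begin{equation}\label{e:iota}
\iota(w)=w+\gamma+i\Delta_n+\wO(1/Q)\quad\text{for }\im w\ge y.
\end{equation}
It remains to show that $\gamma+i\Delta_n=id_n+O(q^{-1/8})$ modulo $1$.

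By \eqref{e:iota} and injectivity, $\im\iota\le\Delta_n+3y$ on $\{\im w<2y\}$. So
Lemma \ref{l:cone} applies to $\ee(i\Delta_n-\iota(w))$. Choose $x$ outside its
exceptional set, outside that of Lemma \ref{l:link}, and outside those of
Proposition \ref{p:flow} for $n$ and $n'$. Our function has modulus close to $1$ at
$x+iy$. Hence $\iota$ varies by $O(y^{1/4})=O(q^{-1/8})$ on $\Gamma(x,y)$.

By Proposition \ref{p:flow}, $z(x,S_{n'})=\Phi_{n'}(w')$ with $w'\in\Gamma(x,y)$,
and $z(x,N_n(x))=\Phi_n(w'')$ with $w''=x+id_n+O(y)$. By the Koebe theorem, the
$\Phi_n$-image of the disk of radius $y$ about $w''$ contains the disk of radius
$Q^{-C}(q^+)^{-1/q}$ about $\Phi_n(w'')$. This radius is much larger than
$(q^+)^{-\kappa}$. So Lemma \ref{l:link} gives $\iota(w')=x+id_n+O(y)$ modulo $1$.
Thus $\iota(x+iy)=x+id_n+O(q^{-1/8})$ modulo $1$. Compare this with \eqref{e:iota}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
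Let $Z$ be the Siegel disk of $f_\ta$, or $Z=\{0\}$ in the Cremer case. Limit points
of rays belong to the Julia set. So it suffices to show that almost every ray
$z(x,s)$ converges to a point of $\ol Z$.

\smallskip\noindent\textbf{Case 1.} \emph{There are infinitely many long levels.}

Let $r_\infty=\lim r_s$. By the Carath\'eodory kernel theorem, $r_\infty=0$ in the
Cremer case, and $\phi_s$ converges to a conformal map onto $Z$ in the Siegel case.
For a long level $n$ put
\[
T_n=\frac1{2\pi}\log\frac{r_{s_n}}{r_\infty}\in(0,\infty],\qquad
X_n(x)=\Phi_n(\Gamma(x,2T_n)).
\]
Then $T_n=\Delta_n+T_{n'}$, and $\Delta_n$ is much larger than $q_n^{-1/8}$. Consider
the exceptional sets of Proposition \ref{p:flow}, of Lemma \ref{l:link}, and of
Lemma \ref{l:cone} for $\Phi_{n'}$ with height $y$. Their measures are
$O(q_n^{-1/8})$. By the Borel--Cantelli lemma, almost every $x$ avoids them for all
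large $n$. For such $x$ and $n$, two statements hold.

\begin{enumerate}
\item The part $S_n\le s\le S_{n'}$ of the ray lies within $Cq_n^{-1/8}$ of $X_n(x)$.
Indeed, up to time $N_n(x)$ it lies in $X_n(x)$ by Proposition \ref{p:flow}, since
$y$ is much smaller than $(\log S_n)/q_n$. After that, Lemma \ref{l:link} applies.
\item The set $X_{n'}(x)$ lies within $Cq_n^{-1/8}$ of $X_n(x)$. Indeed, the part
with $\im w\ge y$ lies in $X_n(x)$ by Lemma \ref{l:shift}. The rest lies in
$\Phi_{n'}(\Gamma(x,y))$, which has diameter $O(q_n^{-1/8})$ and contains
$z(x,S_{n'})$.
\end{enumerate}

Summing the errors, we see that the whole tail $s\ge S_n$ lies within $Cq_n^{-1/8}$
of $X_n(x)$.

Fix a small $\eta>0$. By Lemma \ref{l:cone}, the set $\Phi_n(\Gamma(x,\eta))$ has
diameter at most $C\eta^{1/4}$ for $x$ outside a set of measure $C\eta^{1/4}$. In
the Cremer case, $|\Phi_n(w)|\le Cr_{s_n}/\eta^2\to0$ for $\im w\ge\eta$. In the
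Siegel case, $2T_n<\eta$ and $\Phi_n(x+i\eta)\in Z$ for large $n$. In both cases
$\diam X_n(x)$ and $\dist(X_n(x),Z)$ tend to $0$ in measure, and hence almost
everywhere along a subsequence. This settles Case 1.

\smallskip\noindent\textbf{Case 2.} \emph{There are finitely many long levels.}

Let $\ta_l$ have the same first $l$ partial quotients as $\ta$, followed by ones.
Fix a large $n$, and put $\eta=1/q_n$. For $l>n$, apply Proposition \ref{p:tail} to
$\ta_l$ and Lemma \ref{l:cone} to $\vp_{\ta_l}\circ\ee$. Outside a set of measure
$Cq_n^{-\kappa}$, all points $z_{\ta_l}(t_{\ta_l}(x),s)$ with $s\ge q_n$ are within
$Cq_n^{-\kappa}$ of $\vp_{\ta_l}(\ee(x+i\eta))$.

The points $x$ that are non-exceptional for infinitely many $l$ have measure at least
$1-Cq_n^{-\kappa}$. For $x\notin\Z\ta$ we have $t_{\ta_l}(x)\to t_\ta(x)$. Any limit
of the maps $\vp_{\ta_l}$ either vanishes identically or linearizes $f_\ta$, so it
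takes values in $Z$. Hence, for these $x$, the tail $s\ge q_n$ of $z(x,s)$ lies
within $Cq_n^{-\kappa}$ of a single point of $Z$. Let $n\to\infty$.
\end{proof}

For cycles of higher period we use the following facts about tuning.

\begin{thm}[\cite{DH}, {\cite[\S8]{Mi2}}]\label{t:tune}
Let a quadratic polynomial $P$ have an irrationally neutral cycle of period $m$. Then
$P^m$ has a quadratic-like restriction $U\to V$, hybrid equivalent to some $f_\ta$,
such that a point of the cycle corresponds to $0$. There are a time $s_0$ and a
non-empty compact set $\mathcal C\subset\T$ (the tuned angles), mapped two-to-one onto
itself by $t\mapsto2^mt$, such that the parts $s\ge s_0$ of the rays of $P$ with
arguments in $\mathcal C$ lie in $U$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{c:per}]
Repelling and parabolic points are covered by \cite[\S18]{Mi1}. For an irrationally
neutral cycle, let $K^*$ be the filled Julia set of the map from Theorem
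\ref{t:tune}. As in \cite{BOT}, let $\psi^*$ be the hybrid conjugacy followed by the
B\"ottcher map of $f_\ta$. Near $K^*$ and outside it, $\psi^*$ conjugates $P^m$ to
$\zeta\mapsto\zeta^2$. After increasing $s_0$, it is defined on the parts $s\ge s_0$
of all rays with arguments $t\in\mathcal C$.

The image of the part $s_0+km\le s\le s_0+(k+1)m$ of such a ray is a pullback under
$\zeta^{2^k}$ of a member of a fixed compact family of arcs. Hence the image of the
ray converges to a point $\ee(\tau(t))$ and stays a bounded hyperbolic distance from
the radius at this point. The map $\tau:\mathcal C\to\T$ is continuous. It sends the
two preimages of $t$ in $\mathcal C$ to the two halves of $\tau(t)$. So
$\tau(\mathcal C)$ is closed and backward invariant under doubling, and therefore
equals $\T$.

Suppose that the ray of $f_\ta$ with argument $\tau(t)$ lands. Any curve that tends
to $K_\ta$ within a bounded hyperbolic distance of it lands at the same point. Hence
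the ray of $P$ with argument $t$ lands at the corresponding point of $K^*$. Apply
Theorem \ref{t:main}, and then map the rays around the cycle by $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cut}]
The second claim follows from Theorem \ref{t:main} and \cite{SZ}. For the first,
write $f=f_\ta$, $\om=\om_\ta$ and $J=J(f)$. Let $E$ be the dense set of
$x\notin\Z\ta$ whose rays land at $0$; then $E+\ta\subset E$. For $x_1\ne x_2$ in
$E$, the two rays bound an open sector $W(x_1,x_2)$ that contains the rays of the
points of the arc $(x_1,x_2)$. For $z\in J\sm\{0\}$ there is a unique $\beta(z)\in\T$
such that $z\in W(x_1,x_2)$ whenever $\beta(z)\in(x_1,x_2)$. The map $\beta$ is
continuous. Points with different values of $\beta$ are separated by two rays, so
$\beta$ is constant on components of $J\sm\{0\}$.

If $0\notin[x_1,x_2]$, the arguments in $W(x_1,x_2)$ fill an arc shorter than $1/2$.
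The sector is then disjoint from its reflection about $\om$. So it does not contain
$\om$, and $f$ maps it homeomorphically onto $W(x_1+\ta,x_2+\ta)$. It follows that
$\beta(\om)=0$, and that $\beta(f(z))=\beta(z)+\ta$ if $\beta(z)\ne0$. The critical
value has no preimage other than $\om$, so $\beta(f(\om))=\ta$. Therefore
$\beta(f^k(\om))=k\ta$ for all $k\ge0$.

By Ma\~n\'e's theorem \cite{Ma}, $\om$ is recurrent, and so is each $f^k(\om)$. Let
$Y$ be the closure of the set of points $f^k(\om)$ with $|f^k(\om)-\om|<1/4$. This is
a compact subset of $J\sm\{0\}$. Each value $k\ta$ taken at one of these points is a
limit of other such values. So $\beta(Y)$ is a non-empty perfect set, and it has the
cardinality of the continuum.
\end{proof}

\end{document}
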